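# The smooth embedding dimension of ℝP⁶ and ℝP⁷ is eleven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ℝP⁶ does not embed smoothly in ℝ¹⁰ and that ℝP⁷ embeds smoothly in ℝ¹¹. This settles the two smallest open cases of the embedding problem for real projective spaces. We first reglue a product piece of ℝP⁶ to obtain a homotopy projective space that does embed in ℝ¹⁰. A double point invariant then shows that the two manifolds cannot both embed.

## 1. Introduction

Let $e(n)$ be the least $m$ such that $\mathbb{RP}^n$ embeds smoothly in $\mathbb R^m$. Determining $e(n)$ is a problem of Chern in Hirzebruch's 1954 list, which singles out $n=6$ (see [Ko]). The value is known for $n\le5$ and for $n=8,9,10$. In the two remaining cases below 11, the best bounds I know of are
$$9\le e(6)\le 11,\qquad 9\le e(7)\le 12 .$$
They go back to Epstein–Schwarzenberger [ES] and Mahowald [M1, M2], and are recorded as the best known in [GL, Remark 1.5]; see also [DGL, §3].

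Rees [Re] constructed a piecewise linear embedding $\mathbb{RP}^7\subset\mathbb R^{10}$. González [Go] raised the problems of finding smooth embeddings $\mathbb{RP}^6\subset\mathbb R^{10}$ and $\mathbb{RP}^7\subset\mathbb R^{11}$. We settle both.

**Theorem A.**

1. $\mathbb{RP}^6$ has no smooth embedding in $\mathbb R^{10}$.
2. $\mathbb{RP}^7$ has a smooth embedding in $\mathbb R^{11}$ with trivial normal bundle.

Since $\mathbb{RP}^6\subset\mathbb{RP}^7$, it follows that $e(6)=e(7)=11$.

**Theorem B.** Some closed smooth manifold homotopy equivalent to $\mathbb{RP}^6$ embeds smoothly in $\mathbb R^{10}$.

Thus $e(n)$ is determined for all $n\le10$, and Rees's embedding cannot be smoothed, even on $\mathbb{RP}^6$. The symmetric topological complexity $\mathrm{TC}^S(\mathbb{RP}^n)$ was known to equal $e(n)$ except possibly for $n=6,7,11,12,14,15$. Since $\mathrm{TC}^S(\mathbb{RP}^6)=9$ and $\mathrm{TC}^S(\mathbb{RP}^7)\le10$ [GL], the equality fails for $n=6,7$.

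**Method.** Avvakumov [Av] classifies links of 3-manifolds in $S^6$ by cutting out solid tori and regluing them so that the manifolds become spheres, where the answer is known. One embedding of the common part is closed up in two ways, and the results are compared by intersection invariants.

Our construction, for an existence problem, is similar in outline. We cut $D^4\times\mathbb{RP}^2$ out of $\mathbb{RP}^6$, fix an embedding of the remaining part, and reglue with a $k$-fold twist. The resulting manifolds $X_k$ are those of Hirsch and Milnor [HM]. The obstruction to closing up the embedding fibrewise is $10k-4$ times an element of 2-power order, so it vanishes for some $k\equiv2\pmod 4$ (§4). We then compare $X_k$ with $\mathbb{RP}^6$ in a bordism group of immersions (§§5–7). The same embedding of $X_k$, combined with a construction of Browder, gives the embedding of $\mathbb{RP}^7$ (§8).

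## 2. Notation and quoted results

Manifolds, immersions and embeddings are smooth. Cohomology has coefficients $\mathbb Z/2$ unless indicated. We write $P=\mathbb{RP}^\infty$, and $\eta,\nu$ for the Hopf classes.

A *homotopy $\mathbb{RP}^6$* is a closed manifold $X\simeq\mathbb{RP}^6$. Its universal cover is $\tilde X$, its nontrivial line bundle is $\xi$, and $y=w_1(\xi)$.

The group
$$G=\pi_7^s(P)=\pi_9^s(\Sigma^2P)=\pi_{10}^s(\Sigma^3P)$$
is the bordism group of closed 6-manifolds $X$ with a line bundle $\lambda$ and a stable framing of $TX\oplus\lambda$. An embedding $X\subset\mathbb R^{10}$ with normal bundle identified with $\lambda\oplus\mathbb R^3$ gives a class $[X]\in G$. By the Pontryagin–Thom construction, this class lies in the image of $\pi_{10}(\Sigma^3P)\to G$.

A codimension 3 immersion is *structured* if its normal bundle is identified with $\lambda\oplus\mathbb R^2$ for a line bundle $\lambda$.

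**(F1) Bordism of immersions** [Wl, KS]. The bordism group of structured immersions of closed manifolds in a closed manifold $N$ is the group of stable maps $\{N_+,\Sigma^2P\}$. For immersions in $\mathbb R^9$ it is $G$.

**(F2) Stable homotopy of $P$** [Li]. For $i=1,2,3,4$ the groups $\pi_i^s(P)$ are $\mathbb Z/2,\ \mathbb Z/2,\ \mathbb Z/8,\ \mathbb Z/2$, and
$$G\cong\mathbb Z/16\oplus\mathbb Z/2 .$$
If $\iota$ generates $\pi_1^s(P)$, then $\iota\eta$ and $\iota\eta^2$ are nonzero, since the Kahn–Priddy map sends them to $\eta^2$ and $\eta^3$.

**(F3) Compression** [RS]. A closed manifold $X^6\subset\mathbb R^9\times\mathbb R$ with a nowhere zero normal field can be isotoped so that the field is vertical. Its projection to $\mathbb R^9$ is then an immersion whose normal bundle is the complement of the field.

**(F4) The EHP sequence** [Mi]. Put $D_2Z=(Z\wedge Z)_{h\mathbb Z/2}$. For a 3-connected complex $Z$ there is a natural exact sequence
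$$\pi_{10}(Z)\to\pi_{10}^s(Z)\xrightarrow{H}\pi_{10}^s(D_2Z)\xrightarrow{\partial}\pi_9(Z)\to\pi_9^s(Z).$$
For $Z=S^4$, the map $\partial$ takes $\eta^2$ on the bottom cell $S^8\subset D_2S^4$ to $[\iota_4,\iota_4]\circ\eta^2$.

**(F5) Brown's invariant** [Bn]. Suppose that $\chi(Sq^4)$ kills the Thom class of a bordism theory, where $\chi$ is the conjugation of the Steenrod algebra. Then there is a homomorphism $\beta$ from its 6-dimensional bordism group to $\mathbb Z/8$ with the following property. For each $X$ there is a function $q:H^3(X)\to\mathbb Z/4$ satisfying
$$q(c+c')=q(c)+q(c')+2\langle cc',[X]\rangle,$$
such that $\sum_c i^{q(c)}$ has argument $2\pi\beta[X]/8$.

**(F6) Embedding calculus** [We, GW, GK]. Let $E=\mathrm{Emb}(\mathbb{RP}^2,\mathbb R^6)$, based at $f$. There is a tower $E\to E_3\to E_2\to E_1$ with these properties.

- The map $E\to E_3$ is 5-connected.
- $E_1$ is the space of bundle monomorphisms $T\mathbb{RP}^2\to\mathbb R^6$. It is a section space over $\mathbb{RP}^2$ whose fibre is equivalent to the Stiefel manifold $V_{6,2}$.
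- For $r=2,3$, the homotopy fibre of $E_r\to E_{r-1}$ is the space of compactly supported sections of a pointed fibration over the space $C_r$ of $r$-element subsets of $\mathbb{RP}^2$. The fibre over $S$ is the total homotopy fibre of the cube $(S'\subset S)\mapsto\mathrm{Emb}(S',\mathbb R^6)$, based at $f|_S$. It is equivalent to $S^5$ for $r=2$, and is 8-connected for $r=3$.

## 3. The two possible normal bundles

Let $\ell:S^3\to SO(4)$ be left quaternion multiplication, and put $\theta=\ell\circ\eta^2\in\pi_5(SO(4))$. We also write $\theta$ for the corresponding bundle over $S^6$.

On a homotopy $\mathbb{RP}^6$, $X$, let $\zeta_0=\xi\oplus\mathbb R^3$. Let $\zeta_1$ be the pullback of $\zeta_0\vee\theta$ under the pinch map $X\to X\vee S^6$.

**Lemma 1.** The normal bundle of an embedding $X\subset\mathbb R^{10}$ is isomorphic to $\zeta_0$ or $\zeta_1$. If its pullback to $\tilde X$ is trivial, it is isomorphic to $\zeta_0$.

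*Proof.* Stiefel–Whitney classes are homotopy invariants, so the normal bundle has total class $(1+y)^{-7}=1+y$. It therefore has the same $w_1$ and $w_2$ as $\zeta_0$. The remaining obstructions to an isomorphism with $\zeta_0$ lie in $H^i(X;\pi_{i-1}SO(4))$ for $i=4,5,6$.

Here $\pi_{i-1}SO(4)=\pi_{i-1}S^3\oplus\pi_{i-1}S^3$. The monodromy is conjugation by a reflection, which interchanges the summands. By Shapiro's lemma the obstruction group is $H^i(\tilde X;\pi_{i-1}S^3)$. It vanishes for $i=4,5$. For $i=6$ it is $\mathbb Z/2$, generated by the cochain with value $\theta=(\eta^2,0)$ on one top cell. This proves the first assertion.

The pullback of $\zeta_1$ to $\tilde X\simeq S^6$ is classified by $(\eta^2,0)+(0,\eta^2)\neq0$. This proves the second. ∎

## 4. Regluing ℝP⁶

Let $D^4\subset\mathbb H$ be the unit ball, $S^3$ its boundary, and $S^2$ the unit imaginary quaternions. Define $\rho:S^3\to SO(3)$ by $\rho(z)a=zaz^{-1}$. Put
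$$\tilde A=\{(z,b)\in D^4\times S^3:\operatorname{Re}(b\bar z)=0\},\qquad \tilde B=D^4\times S^2 .$$
The projection to $b$ makes $\tilde A$ a $D^3$-bundle over $S^3$. Dividing by the antipodal map in the second coordinate gives
$$A\subset D^4\times\mathbb{RP}^3,\qquad B=D^4\times\mathbb{RP}^2 .$$
For $k\in\mathbb Z$, glue by the equivariant diffeomorphism
$$\partial\tilde B\to\partial\tilde A,\qquad (z,a)\mapsto (z,\;z^kaz^{1-k})=\bigl(z,\;(\rho(z)^ka)\,z\bigr). \tag{1}$$
Call the results $\tilde X_k$ and $X_k=A\cup B$.

For $k=0$, the maps $(z,b)\mapsto(b\bar z,b)$ and $(z,a)\mapsto(a,az)$ identify $\tilde X_0$ equivariantly with $\partial(D^3\times D^4)$. Hence $X_0=\mathbb{RP}^6$.

For every $k$, the boundary $S^3\times S^2$ maps isomorphically on $H_2$ to $\tilde B$. It also maps isomorphically on $H_3$ to $\tilde A$, because $z\mapsto z^kaz^{1-k}$ has degree one. By van Kampen and Mayer–Vietoris, $\tilde X_k$ is a homotopy sphere. Its free quotient $X_k$ is therefore a homotopy $\mathbb{RP}^6$.

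**Lemma 2.** Every element of $\pi_3(E)$ has order a power of 2.

*Proof.* By (F6), it suffices to prove this for $E_1$ and for the two homotopy fibres. For compactly supported sections with base $C$ and fibre $F$, obstruction theory filters $\pi_3$ by subquotients of the groups $H_c^p(C;\pi_{p+3}F)$. We check that all these groups are 2-primary torsion.

*The space $E_1$.* Since $V_{6,2}$ is 3-connected, only $p=1,2$ occur. The group for $p=1$ is killed by 2, by the transfer to $S^2$. For $p=2$, projection to the first vector gives a map $\pi_5V_{6,2}\to\pi_5S^5=\mathbb Z$ with kernel of order at most 2. The monodromy may be taken to reverse the second vector, so it acts trivially on the image. Finally, $H^2(\mathbb{RP}^2;\mathbb Z)=\mathbb Z/2$.

*The fibre for $r=2$.* Here $p=2,3,4$. For $p=3,4$ the coefficients are $\mathbb Z/2$. For $p=2$, Poincaré duality identifies the group with $H_2(C_2)$ with twisted integer coefficients. These coefficients become trivial on the 8-fold cover
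$$\{(a,a')\in S^2\times S^2:a\ne\pm a'\}\simeq\mathbb{RP}^3 .$$
As $H_2(\mathbb{RP}^3;\mathbb Z)=0$, the group is killed by 8.

*The fibre for $r=3$.* Only $p=6$ occurs. By duality, the group is the group of coinvariants of $\pi_9F$ twisted by the orientation character of $C_3$. Move one point around a one-sided curve that misses the other two. This loop reverses the orientation of $C_3$. It acts trivially on $\pi_9F$, because the ordered configuration space of $\mathbb R^6$ is simply connected. So the coinvariants are killed by 2. ∎

The next proposition proves Theorem B.

**Proposition 3.** For some positive $k\equiv2\pmod4$, the manifold $X_k$ embeds in $\mathbb R^{10}$ with normal bundle $\zeta_0$.

*Proof.* **Step 1: the common part.** Embed $\mathbb{RP}^3$ in $\mathbb R^6=\operatorname{Im}\mathbb H\oplus\operatorname{Im}\mathbb H$ by
$$\psi(\pm b)=(b^{-1}\mathbf i\,b,\;b^{-1}\mathbf j\,b).$$
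Then $\psi(bz)=R(z)\psi(b)$, where $R(z)=\rho(z)^{-1}\oplus\rho(z)^{-1}$. The map $\mathrm{id}\times\psi$ embeds $A$ properly in $D^4\times\mathbb R^6$, as a radial product near the boundary.

The image of $\psi$ is a free $SO(3)$-orbit, so it has an invariant conormal framing. Together with the differential of $\operatorname{Re}(b\bar z)$, this trivializes the normal bundle of $A$ pulled back to $\tilde A$.

Let $\hat E$ be the space of embeddings $\mathbb{RP}^2\to\mathbb R^6$ equipped with a trivialization of the normal bundle pulled back to $S^2$. The forgetful map $\hat E\to E$ is a fibration with fibre $\mathrm{Map}(S^2,GL_4(\mathbb R))$. On both spaces, $SO(6)$ acts by postcomposition and $SO(3)$ by precomposition.

The slice of $A$ over $z=1$ is a point $\hat f\in\hat E$ lying over $f=\psi|_{\mathbb{RP}^2}$. By (1) and equivariance, the slice over $z\in S^3$, parametrized from $B$, is
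$$\hat f_z=R(z)\circ\hat f\circ\rho(z)^k. \tag{2}$$

**Step 2: the class of the boundary family.** Take $\ell\oplus1$ as the generator of $\pi_3SO(6)=\mathbb Z$. A real representation of $S^3$ with nonzero weights $\pm n_1,\dots,\pm n_s$ has class $\frac12\sum n_i^2$, as one sees from its first Pontryagin class. Thus $\rho$ has class 2, and $R$ has class $-4$. The representation on traceless symmetric $3\times3$ matrices has nonzero weights $\pm2,\pm4$, so it has class 10.

Let $\hat\omega\in\pi_3(\hat E,\hat f)$ be the image of the generator under the $SO(6)$-orbit map. Let $\hat\tau$ be the class of $z\mapsto\hat f\circ\rho(z)$. The family (2) has class $-4\hat\omega+k\hat\tau$.

The images $\omega,\tau$ of these classes in $\pi_3(E)$ satisfy
$$\tau=10\,\omega. \tag{3}$$
Indeed, $E$ is connected by general position, so we may check (3) at any base point. At the Veronese embedding $a\mapsto aa^T-\frac13I\in\mathbb R^5\subset\mathbb R^6$, it follows from equivariance.

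**Step 3: the choice of $k$.** By Lemma 2, $2^m\omega=0$ for some $m\ge2$. Choose $k>0$ with $5k\equiv2\pmod{2^m}$. Then $k\equiv2\pmod4$, and $2^{m+1}$ divides $10k-4$.

Let $\Gamma$ be the kernel of $\pi_3\hat E\to\pi_3E$. It contains $2^m\hat\omega$ and $\hat\tau-10\hat\omega$. Hence
$$-4\hat\omega+k\hat\tau=(10k-4)\hat\omega+k(\hat\tau-10\hat\omega)\in2\Gamma .$$
The group $\Gamma$ is the image of
$$\pi_3\mathrm{Map}(S^2,SO(4))=\pi_3SO(4)\oplus\pi_5SO(4).$$
The first summand comes from constant maps on $S^2$, and the second is killed by 2. So (2) is homotopic to a family in which the embedding is constantly $f$ and the trivialization is that of $\hat f$ multiplied by some map $c:S^3\to SO(4)$.

**Step 4: closing up.** Use this homotopy on a collar of $\partial D^4$, and use the constant embedding $f$ on the rest of $D^4$. The graph of this family embeds $B$ in a second copy of $D^4\times\mathbb R^6$, matching $A$ along the boundary. We obtain
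$$X_k\subset S^4\times\mathbb R^6\subset\mathbb R^{10}.$$

The normal bundle pulled back to $\tilde X_k$ is obtained from trivial bundles on $\tilde A$ and $\tilde B$ by the transition function $(z,a)\mapsto c(z)^{\pm1}$. Contracting $S^2$ to $1$ in $S^3$ shows that this function is homotopic to $c(z^kaz^{1-k})^{\pm1}=c(b)^{\pm1}$, which extends over $\tilde A$. The pulled-back bundle is therefore trivial, and Lemma 1 finishes the proof. ∎

## 5. The effect of regluing on the bordism class

We use two homomorphisms $\beta,\mu:G\to\mathbb Z/8$.

The operation $\chi(Sq^4)=Sq^4+Sq^3Sq^1$ kills $H^1(P)$, so (F5) provides a homomorphism $\beta$. Fix one. For a homotopy $\mathbb{RP}^6$ we have $H^3=\{0,y^3\}$ and $y^6\neq0$. Hence $q(y^3)=\pm1$, and
$$\beta[X]=\pm1 \tag{4}$$
for every stable framing of $TX\oplus\xi$.

The second homomorphism is a characteristic surface invariant, as in Kirby–Taylor [KT]. Given a representative $(X,\lambda)$, let $\Sigma$ be the zero set of a transverse section of $\lambda\otimes\mathbb H$. Then $T\Sigma\oplus\lambda\oplus(\lambda\otimes\mathbb H)$ is stably framed. The bundle $\lambda\otimes\mathbb H$ has a canonical spin structure, because its structure group lies in the simply connected group $\ell(S^3)$.

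Thus $T\Sigma\oplus\lambda$ acquires a spin structure, which is a $\mathrm{Pin}^-$ structure on $\Sigma$. Set
$$\mu[X]=[\Sigma]\in\Omega_2^{\mathrm{Pin}^-}\cong\mathbb Z/8 .$$
Applying the same construction to bordisms shows that $\mu$ is a well-defined homomorphism.

The two $\mathrm{Pin}^-$ structures on $\mathbb{RP}^2$ represent $1$ and $-1$ [KT]. On $\mathbb{RP}^6$, four homogeneous coordinates give a section with zero set $\mathbb{RP}^2$. So for every stable framing,
$$\mu[\mathbb{RP}^6]=\pm1. \tag{5}$$

**Lemma 4.** For $k\ge1$ and every stable framing of $TX_k\oplus\xi$, we have $\mu[X_k]=\pm(2k-1)$.

*Proof.* Sections of $\xi\otimes\mathbb H$ are odd maps $\tilde X_k\to\mathbb H$. On $\tilde A$ take the nowhere zero map $b$. On $\partial\tilde B$ it equals $z^kaz^{1-k}$.

In $\pi_3SO(4)$, the class of $z\mapsto(a\mapsto z^kaz^{1-k})$ is $k$ times the class of $a\mapsto za$ plus $k-1$ times the class of $a\mapsto a\bar z$. We can therefore extend the section over $\tilde B$ as $M(z)a$, where $M:D^4\to\mathrm{End}_{\mathbb R}\mathbb H$ is invertible except at $2k-1$ points. In a translated coordinate $v$, the section is $va$ near $k$ of these points and $a\bar v$ near the others.

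Each point contributes one transverse copy of $\mathbb{RP}^2$ to the zero set. Its class $\epsilon=\pm1$ depends only on the local model, since moving the point in $D^4$ gives a bordism. We compare both models with a third model, $av$.

First, $\epsilon(a\bar v)=-\epsilon(av)$. These two models have opposite classes in $\pi_3SO(4)$. So there is a section on $B$ with exactly one zero component of each type that equals $a$ near the boundary. A generic homotopy, relative to the boundary, to the nowhere zero section $a$ gives a null-bordism of their union.

Second, $\epsilon(va)=-\epsilon(av)$. The two identifications of the normal bundle with $\xi\otimes\mathbb H$ differ by the map
$$\mathbb{RP}^2\to SO(4),\qquad \pm a\mapsto(v\mapsto a^{-1}va).$$
A path from $a$ to $-a$ lifts to a non-closed path in $\mathrm{Spin}(4)=S^3\times S^3$. The map is therefore nontrivial on $\pi_1$, and the two induced $\mathrm{Pin}^-$ structures differ.

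Hence $\epsilon(va)=\epsilon(a\bar v)$, and all $2k-1$ contributions agree. ∎

Let $x\in G$ be the class of the embedding in Proposition 3, for some identification of its normal bundle with $\zeta_0$. Since $k\equiv2\pmod4$,
$$\mu(x)=\pm3,\qquad\beta(x)=\pm1. \tag{6}$$
Every homomorphism $\mathbb Z/16\oplus\mathbb Z/2\to\mathbb Z/8$ takes even values on elements of order at most 8. Thus $x$ has order 16, and **the subgroup $\langle x\rangle$ has index two in $G$.**

## 6. Double points

Let $\mathcal D=\mathbb Z/2\wr\mathbb Z/2$ be the dihedral group of order 8. Over $B\mathcal D$, let $\gamma$ be the standard plane bundle, and let $L$ be the line bundle recording interchange of the two factors. Then $T_r:=D_2(\Sigma^rP)$ is the Thom space of $\gamma\oplus r(\mathbb R\oplus L)$.

Write $U$ for its Thom class, and put $t=w_1(L)$, $u=w_1(\gamma)$ and $w=w_2(\gamma)$. We use the standard relations $t^2=tu$ and $Sq^1w=uw$ (see, for example, [GL, §2] for the first).

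**Lemma 5.** In $H^*(T_2)$ we have $Sq^4U=Sq^1(twU)$. In $H^*(T_3)$ we have $Sq^2(tU)=Sq^1(wU)$.

*Proof.* The total square is $Sq\,U=(1+u+w)(1+t)^rU$.

For $r=2$ this gives $Sq^1U=uU$ and $Sq^4U=t^2wU$. Also $Sq^1(twU)=(t^2w+tuw+tuw)U=t^2wU$.

For $r=3$ it gives $Sq^1U=(u+t)U$ and $Sq^2U=wU$. By the Cartan formula, both sides of the second identity equal $twU$. ∎

Let $g:X^6\looparrowright\mathbb R^9$ be a self-transverse structured immersion. Its double point manifold consists of the unordered pairs $\{p,q\}$ with $p\ne q$ and $g(p)=g(q)$. This is a closed 3-manifold immersed in $\mathbb R^9$, whose normal space is the unordered sum of the normal spaces at $p$ and $q$. Applying the same construction to generic bordisms gives a homomorphism [KS]
$$\delta:G\to\pi_9^s(T_2).$$

**Lemma 6.** There is a class $\kappa$ in the image of $\pi_{10}(\Sigma^3P)\to G$ with $\delta(\kappa)\ne0$.

*Proof.* Choose a framed embedding $S^3\times\mathbb R^6\subset\mathbb R^9$ representing $\nu$. Let $\phi:S^3\looparrowright\mathbb R^6$ be Whitney's immersion with one double point. Its normal bundle is trivial, since $\pi_2SO(3)=0$. Choose a framing, and let $\kappa$ be the class of
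$$\mathrm{id}\times\phi:S^3\times S^3\looparrowright\mathbb R^9 .$$
A function separating the two preimages of the double point of $\phi$ lifts this immersion to an embedding in $\mathbb R^{10}$. So $\kappa$ lies in the stated image.

The double point manifold is the original framed $S^3$. Thus $\delta(\kappa)$ is $\pm\nu$ on the bottom cell $S^6\subset T_2$. If it vanished, the inclusion of that cell would extend stably to $S^6\cup_\nu e^{10}$. In this complex $Sq^4$ is nonzero on $H^6$, while $H^9=0$. This contradicts the first identity of Lemma 5. ∎

**Lemma 7.** Let $X$ be a homotopy $\mathbb{RP}^6$. A self-transverse structured immersion of a closed 3-manifold in $X$ is null-homologous mod 2. It is null-bordant as a structured immersion if it has an even number of double points.

*Proof.* Put $\Pi_j=\pi_j^s(\Sigma^2P)$. The Atiyah–Hirzebruch spectral sequence for $\{X_+,\Sigma^2P\}$ has terms $H^j(X;\Pi_j)$ for $3\le j\le6$. By (F2), the differential $d_2$ on coefficients $\Pi_3$ or $\Pi_4$ is $Sq^2$ followed by the injection $\eta:\Pi_j\to\Pi_{j+1}$. We have $Sq^2y^2=y^4$ and $Sq^2y^3=y^5$. Consequently:

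- $H^3(X;\Pi_3)\to H^5(X;\Pi_4)$ is injective.
- $H^2(X;\Pi_3)\to H^4(X;\Pi_4)$ is surjective.
- $H^3(X;\Pi_4)\to H^5(X;\Pi_5)$ is surjective, because $\mathbb Z/2\subset\mathbb Z/8$ induces an isomorphism on $H^5(\mathbb{RP}^6;-)$.

Only $H^6(X;\Pi_6)=\mathbb Z/2$ can survive. By (F1), the bordism group has order at most two.

The parity of the number of double points is a bordism invariant. It is odd on a framed Whitney sphere in a chart of $X$. So the group is $\mathbb Z/2$, detected by this parity and generated by a null-homologous immersion. ∎

**Proposition 8.** If a homotopy $\mathbb{RP}^6$, $X$, is embedded in $\mathbb R^{10}$ with normal bundle identified with $\zeta_0$, then $\delta[X]=0$.

*Proof.* By (F3) and a small perturbation, the embedding has the form
$$(g,h):X\to\mathbb R^9\times\mathbb R,$$
where $g$ is a self-transverse structured immersion representing $[X]$. It has a finite number $n$ of triple points and no quadruple points.

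The height $h$ separates the points in each fibre of $g$. So the double point manifold is identified with
$$\Delta=\{(p,q):g(p)=g(q),\ h(p)>h(q)\}.$$
The projections $f_1,f_2:\Delta\to X$ are immersions. The normal bundle of $f_1$ is $f_2^*(\xi\oplus\mathbb R^2)$, so $f_1$ is structured.

Consider a triple point with preimages $p,q,r$ in decreasing order of height. It gives exactly one double point of $f_1$, from the pairs $(p,q)$ and $(p,r)$. It also gives exactly one intersection of $f_1$ with $f_2$, from the pairs $(q,r)$ and $(p,q)$. These intersections are transverse, and there are no others.

By Lemma 7, $f_{1*}[\Delta]=0$ mod 2. Therefore
$$n\equiv f_{1*}[\Delta]\cdot f_{2*}[\Delta]=0\pmod2 .$$
So $f_1$ has an even number of double points. By Lemma 7 again, it bounds a structured immersion $V^4\looparrowright X\times[0,1]$, with normal bundle $\lambda\oplus\mathbb R^2$.

Compose this immersion with $g\times\mathrm{id}$. We get an immersion $V\looparrowright\mathbb R^9\times[0,1]$ with normal bundle
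$$(\xi\oplus\mathbb R^2)\oplus(\lambda\oplus\mathbb R^2).$$
On the boundary, this is the normal structure of $\Delta$ used to define $\delta$. Hence $\delta[X]=0$. ∎

**Corollary 9.** We have $\ker\delta=\langle x\rangle$, and the map $\pi_{10}(\Sigma^3P)\to G$ is surjective.

*Proof.* By Proposition 8, $\ker\delta$ contains the index two subgroup $\langle x\rangle$. By Lemma 6, it does not contain $\kappa$. Hence $\ker\delta=\langle x\rangle$, and $x,\kappa$ generate $G$. Both classes lie in the image of $\pi_{10}(\Sigma^3P)$. ∎

## 7. ℝP⁶ does not embed in ℝ¹⁰

We first exclude the second normal bundle.

**Lemma 10.** No homotopy $\mathbb{RP}^6$ embeds in $\mathbb R^{10}$ with normal bundle $\zeta_1$.

*Proof.* Let $j:S^4\to\Sigma^3P$ be the bottom cell. The Thom space of $\theta$ is $S^4\cup_{J\theta}e^{10}$, where $J\theta\in\pi_9(S^4)$ is the value of the $J$-homomorphism. An embedding with normal bundle $\zeta_1$ would give a composite
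$$S^{10}\to\mathrm{Th}(\zeta_1)\to\mathrm{Th}(\zeta_0)\cup_{S^4}\mathrm{Th}(\theta)\to\Sigma^3P\cup_{j\circ J\theta}e^{10}$$
of degree $\pm1$ on the last cell. By the relative Hurewicz theorem, this forces $j\circ J\theta=0$. We show that $j\circ J\theta\neq0$.

Since $\pi_5^s=0$, (F4) gives a class $d\in\pi_{10}^s(D_2S^4)$ with $\partial d=J\theta$. The element $J\theta=J(\ell)\circ\eta^2$ has Hopf invariant $\eta^2\ne0$ in $\pi_9(S^7)$, because $J(\ell)$ has Hopf invariant $\pm1$. In contrast, $[\iota_4,\iota_4]\circ\eta^2$ has Hopf invariant $2\eta^2=0$. So $d$ does not come from the bottom cell $S^8$, and its image in $\pi_{10}^s(D_2S^4/S^8)$ is nonzero.

The space $D_2S^4$ is the Thom space of the oriented bundle $4(\mathbb R\oplus L)$ over $\mathbb{RP}^\infty$. Thus $D_2S^4/S^8$ has its bottom cell in dimension 9, and has zero integral homology in dimension 10. Its group $\pi_{10}^s$ is therefore generated by $\eta$ on the 9-cell, and the image of $d$ must be this class. It follows that $Sq^2$ is nonzero on $H^9(C_d)=\mathbb Z/2$, where $C_d$ is the stable mapping cone of $d$.

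Suppose that $(D_2j)_*d=0$. Then $D_2j$ extends to a stable map $C_d\to T_3$. Under this map, $tU$ pulls back to the generator of $H^9(C_d)$.

The class $wU$ pulls back to zero. Indeed, $\gamma$ restricts to $\mathbb R\oplus L$ over $\mathbb{RP}^\infty$, so $w$ restricts to zero, and $H^{10}(C_d)\to H^{10}(D_2S^4)$ is injective. This contradicts the second identity of Lemma 5. Hence $(D_2j)_*d\ne0$.

By Corollary 9 and (F4), the map $\partial$ is injective for $Z=\Sigma^3P$. Therefore $j\circ J\theta=\partial\,(D_2j)_*d\neq0$. ∎

**Proof of Theorem A(1).** Suppose that $\mathbb{RP}^6$ embeds in $\mathbb R^{10}$. By Lemmas 1 and 10, its normal bundle is $\zeta_0$. Choose an identification. Proposition 8 and Corollary 9 give $[\mathbb{RP}^6]=nx$ in $G$ for some integer $n$.

Applying $\beta$ and using (4) and (6), we get $n\equiv\pm1\pmod8$. Applying $\mu$, we then get $\mu[\mathbb{RP}^6]=\pm3$ in $\mathbb Z/8$. This contradicts (5). ∎

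## 8. ℝP⁷ embeds in ℝ¹¹

Put $M=\mathbb{RP}^7$, a parallelizable manifold.

**Lemma 11.** For some stable framing of $M$, the framed bordism class $[M,\mathrm{id}]\in\pi_7^s(M_+)$ is the stabilization of an element $\alpha\in\pi_{10}(\Sigma^3M_+)$.

*Proof.* Since $J:\pi_7(SO)\to\pi_7^s$ is onto, we can change a stable framing in a disc so that $M$ is framed null-bordant. Under the splitting $\Sigma^3M_+\simeq S^3\vee\Sigma^3M$, the class $[M,\mathrm{id}]$ is then $(0,c)$ for some $c\in\pi_{10}^s(\Sigma^3M)$.

The space $D_2(\Sigma^3P)$ is obtained from $D_2(\Sigma^3M)$ by adding cells of dimension at least 15. So the inclusion is an isomorphism on $\pi_{10}^s$. By Corollary 9, the map $H$ in (F4) vanishes for $\Sigma^3P$. Naturality gives $H(c)=0$, and so $c$ comes from $\pi_{10}(\Sigma^3M)$. ∎

**Proof of Theorem A(2).** We use Browder's construction [B1], and give the details because $M$ is not simply connected.

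Let $N=M\times D^4$ and
$$T=\Sigma^3M_+=(M\times S^3)/(M\times *).$$
Let $C$ be the mapping cylinder of the quotient map $\partial N\to T$, with an 11-cell attached to $T$ along $\alpha$. Then $C$ is simply connected.

The union of $N$ and the mapping cylinder is equivalent to $N/(M\times *)$, which is contractible. Hence $Z=N\cup C\simeq S^{11}$. By the five lemma, $(C,\partial N)$ satisfies integral Poincaré duality in dimension 11.

A generator of $\pi_{11}(Z)$ is formed by the 11-cell and a null-homotopy of $\alpha$ in the contractible part. So for a suitably oriented equivalence $g:S^{11}\to Z$, the composite
$$S^{11}\xrightarrow{g}Z\to Z/C=N/\partial N=\Sigma T$$
is $\Sigma\alpha$.

By transversality, we may arrange that $g$ has the form $g'\times\mathrm{id}:M'\times D^4\to N$ on a tubular neighbourhood of a closed submanifold $M'\subset S^{11}$, and maps the complement into $C$. The framed singular manifold $(M',g')$ represents the stable class of $\alpha$. By Lemma 11, there is a framed bordism $W\to M$ from $(M',g')$ to $(M,\mathrm{id})$.

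The manifold
$$Q_0=\bigl(S^{11}\setminus(M'\times\operatorname{int}D^4)\bigr)\cup_{M'\times S^3}(W\times S^3)$$
is stably framed, with boundary $M\times S^3$. It maps to $C$ by $g$ on the first piece and by $W\times S^3\to M\times S^3$ on the second. This is a degree one normal map $(Q_0,\partial Q_0)\to(C,\partial N)$, with the trivial bundle over $C$, and it is the identity on the boundary.

The target $C$ is simply connected and the dimension is odd. By the fundamental theorem of simply connected surgery [B2, Chapter II], surgery in the interior turns this map into a homotopy equivalence $Q\to C$.

Then $N\cup Q$ is a smooth homotopy 11-sphere containing $M\times D^4$. By the h-cobordism theorem, removing an interior point of $Q$ leaves a manifold diffeomorphic to $\mathbb R^{11}$. Thus $\mathbb{RP}^7\times D^4$ embeds smoothly in $\mathbb R^{11}$. ∎
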